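\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}

\title[Rigidity for almost every semigroup]{Rigidity of measures on $\T$ invariant under almost every infinitely generated multiplicative semigroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

For $q\in\N$ let $T_q$ be the map $x\mapsto qx$ of $\T=\R/\Z$. Furstenberg \cite{F} showed that $\T$ is the only infinite closed set invariant under both $T_2$ and $T_3$. The corresponding question for measures is open. It can be asked for every \emph{nonlacunary} multiplicative semigroup $\Sigma\subset\N$, that is, one containing two multiplicatively independent integers. All our measures are Borel probability measures. We call $\Sigma$ \emph{rigid} if each ergodic $\Sigma$-invariant measure on $\T$ is Lebesgue or finitely supported.

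\medskip
\noindent\textbf{Problem} (Furstenberg): \textit{Is every nonlacunary semigroup rigid?}
\medskip

Rudolph \cite{R} and Johnson \cite{J} proved that an ergodic measure of positive entropy is Lebesgue. Einsiedler and Fish \cite{EF} replaced the entropy assumption by a growth assumption on the semigroup.

\begin{theorem}[Einsiedler--Fish]\label{ef}
If $\liminf_{N\to\infty}N^{-\alpha}\#(\Sigma\cap[1,N])>0$ for some $\alpha>0$, then $\Sigma$ is rigid.
\end{theorem}

Huang \cite{Hu}, who attributes this theorem also to Sataev \cite{Sa}, obtained rigidity of $T_p$-ergodic measures for certain much sparser semigroups. These are generated by $p$ and long blocks of the numbers $p^j+1$, and the proof depends on that special form. See \cite{Ho} for recent progress of a different kind in zero entropy.

We show that neither growth nor a special form is needed. Call $E\subset\N$ \emph{thin} if $\#(E\cap[1,N])=O_\alpha(N^\alpha)$ for every $\alpha>0$.

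\begin{theorem}\label{main}
There is a thin set $E\subset\N$ such that every multiplicative semigroup with infinitely many elements outside $E$ is rigid.
\end{theorem}

This contains Theorem \ref{ef}. The point is that one set $E$ serves for all semigroups and all measures, and that the elements outside $E$ may be as sparse as we please. For instance, let $N_j\to\infty$ arbitrarily fast and choose $q_j\le N_j$ uniformly at random. Then the $q_j$ almost surely generate a rigid semigroup. In a natural one-parameter family of semigroups the possible exceptions even have Hausdorff dimension zero (Corollary \ref{generic}), as in the theorem of \cite{EKL} on Littlewood's conjecture.

Theorem \ref{main} comes from a statement about semigroups with nine generators. We write $\widehat\mu(k)=\int e^{2\pi ikx}\,d\mu(x)$.

\begin{theorem}\label{finite}
Let $s_1,\dots,s_8\in\N$ be multiplicatively independent and let $\varepsilon>0$. For every $q\in\N$ outside a thin set, every non-atomic measure $\mu$ invariant under $T_{s_1},\dots,T_{s_8}$ and $T_q$ satisfies
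\[
|\widehat\mu(k)|<\varepsilon\qquad\text{for all }k\ne0 .
\]
\end{theorem}

Thus Furstenberg's problem has an asymptotically positive answer as the ninth generator tends to infinity outside a thin set. We do not obtain exact rigidity for any finitely generated semigroup.

Here is the idea of the proof. Suppose that $N^\alpha$ values $q\le N$ violate Theorem \ref{finite}, and average the offending measures. By Johnson's theorem, a definite part of the mass lies in few intervals of one fixed small length. The central step, Lemma \ref{propagation}, shows that such concentration persists at all much smaller scales. Subadditivity of entropy would give this if nearly all the mass were concentrated, but not for a small part of it. (Compare the effective forms of the Rudolph--Johnson theorem in \cite{BLMV} and \cite{BJ}, which produce only a Lebesgue \emph{component}.) It follows that for some bounded $j$, and with probability bounded below, the pair $(x,q^jx)$ lies in one of $N^{\alpha/2}$ tiny squares. But the square determines $q$, unless $x$ is extremely close to a rational. Lemma \ref{dioph} shows that this is unlikely, and we have a contradiction.

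Playing zero entropy against rational approximation is the strategy of \cite{EF}. Applying Rudolph's theorem to a weak limit, in order to count invariant objects, follows \cite{ELMV}. The principle that a few badly distributed orbits can be eliminated by a random choice is familiar from expander graphs \cite{ALW}.

\section{Main ingredients}

The only rigidity theorem we use is the following.

\begin{theorem}[Johnson \cite{J}]\label{johnson}
Let $\Sigma$ be nonlacunary and let $\mu$ be an ergodic $\Sigma$-invariant measure other than Lebesgue measure. Then $h_\mu(T_p)=0$ for all $p\in\Sigma$.
\end{theorem}

The remaining ingredients come from Diophantine approximation. We use Minkowski's second theorem, and Siegel's lemma in this form: a system of at most $N/2$ homogeneous linear equations in $N$ unknowns, with integer coefficients bounded by $A\ge1$, has a nonzero integer solution bounded by $NA$. Successive minima are always taken with respect to $\Z^K$.

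\begin{theorem}[Davenport's lemma, {\cite[Ch.~IV, \S3]{Sch}}]\label{davenport}
Let $\ell_1,\dots,\ell_K$ be independent linear forms on $\R^K$. Let the successive minima $\lambda_1,\dots,\lambda_K$ of the norm $\max_i|\ell_i|$ be attained at independent integer vectors $z^{(1)},\dots,z^{(K)}$. Suppose that $\rho_1\ge\dots\ge\rho_K>0$ and $\rho_1\lambda_1\le\dots\le\rho_K\lambda_K$. Then for some permutation $\pi$ the norm $\max_i\rho_{\pi(i)}|\ell_i|$ has the following properties for each $j$. Its $j$-th minimum is at most $e^{3K^2}\rho_j\lambda_j$, and it is at least $e^{-3K^2}\rho_j\lambda_j$ on integer vectors outside the span of $z^{(1)},\dots,z^{(j-1)}$.
\end{theorem}

(We have weakened the constants and removed the usual normalizations by scaling.)

The \emph{height} $\mathcal H(\theta)$ of a reduced fraction $\theta=b/a$ is $\max(|a|,|b|)$. Given $d_1,\dots,d_m\in\N$, the \emph{index} of a nonzero polynomial $F$ at $(\theta_1,\dots,\theta_m)$ is the least value of $\sum_h i_h/d_h$ over the monomials $\prod_h(X_h-\theta_h)^{i_h}$ occurring in its Taylor expansion.

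\begin{theorem}[Evertse's form of Roth's lemma, {\cite[Thm.~3]{Ev}}]\label{roth}
Let $m\ge2$ and $d_h\ge2m^3d_{h+1}$ for $h<m$. Let $F\in\Z[X_1,\dots,X_m]$ be nonzero, of degree at most $d_h$ in $X_h$, and let $\|F\|_2$ be the Euclidean norm of its coefficients. If $\theta_1,\dots,\theta_m\in\Q$ satisfy
\[
d_h\log\mathcal H(\theta_h)>(3m^3)^m\bigl(d_1+\dots+d_m+\log\|F\|_2\bigr)\qquad(1\le h\le m),
\]
then the index of $F$ at $(\theta_1,\dots,\theta_m)$ is less than $1$.
\end{theorem}

\section{Proof of Theorems \ref{main} and \ref{finite}}

Fix multiplicatively independent $s_1,\dots,s_8\in\N$. Let $\Sigma_0$ be the semigroup they generate and let $S$ be the set of primes dividing $s_1\cdots s_8$. An \emph{$S$-number} is a positive integer with all its prime factors in $S$. Implied constants depend only on $s_1,\dots,s_8$, and all other constants may also depend on them. We put
\[
F_n=\{s_1^{k_1}\cdots s_8^{k_8}:0\le k_i<n\},\qquad
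\Delta_A(x)=\min_{1\le a\le A}\|ax\|,
\]
where $\|\cdot\|$ is the distance to $\Z$.

We begin by counting good approximations to a real number whose denominators are $S$-numbers.

\begin{definition}
Let $K\ge8$ be an integer. A power of two $L\ge1$ is \textbf{$K$-exceptional} if there are $x\in\R$, $S$-numbers $u_1,\dots,u_K\le e^{KL/4}$ and integers $b_1,\dots,b_K$ such that the fractions $b_i/u_i$ are distinct and $|u_ix-b_i|\le e^{-L}$ for all $i$.
\end{definition}

\begin{lemma}\label{exceptional}
The number of $K$-exceptional powers of two is $O(K^6\log K)$.
\end{lemma}

This is a statement of subspace theorem type. We need a bound polynomial in $K$, whereas the bounds of \cite{EvF} are exponential in the dimension, so we give a proof. It follows the method of Roth and Schmidt \cite{Sch}, with an auxiliary polynomial of the kind used in \cite{FW} and \cite{EvF}, but avoids exterior powers.

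\begin{proof}
\emph{Step 1: a subspace of large height.} Let $L\ge K^5$ be $K$-exceptional. We may assume that $|x|\le\frac12$ and that $u_1$ is the largest $u_i$. Put $Q=e^{(K/4+1)L}$ and
\[
\ell_1(z)=\frac{z_1}{Q},\qquad \ell_i(z)=z_i-\frac{u_i}{u_1}z_1\quad(2\le i\le K).
\]
In the norm $\max_i|\ell_i|$, the vectors $u=(u_i)$ and $b=(b_i)$ have length at most $2e^{-L}$. The successive minima lie in $[1/Q,1]$, and Minkowski's theorem gives
\begin{equation}\label{mink}
1/K!\le Q\lambda_1\cdots\lambda_K\le1 .
\end{equation}
Hence $\lambda_K\ge K^{-1}e^{-3L/8}\ge2e^{-L/2}$, while $\lambda_1\le2e^{-L}$. With $G=L/(2K)$, there is therefore $1\le k<K$ such that
\[
\lambda_{k+1}\ge e^G\max(\lambda_k,2e^{-L}).
\]
Let $V$ be the rational span of $k$ independent integer vectors of length at most $\lambda_k$. It contains every integer vector shorter than $\lambda_{k+1}$, in particular $u$ and $b$. So the $k$-dimensional space
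\[
W=\{(z_1/u_1,\dots,z_K/u_K):z\in V\}\subset\Q^K
\]
contains $(1,\dots,1)$ and a vector with distinct coordinates. For a suitable set $I$ of $k$ indices, $W$ is the common kernel of forms
\[
n_j(r)=r_j-\sum_{i\in I}\theta_{ji}r_i\qquad(j\notin I)
\]
with $\theta_{ji}\in\Q$. We claim that some coefficient $\theta=\theta_{j_0i_0}$ satisfies
\begin{equation}\label{height}
\log\mathcal H(\theta)\ge L/(4K^2).
\end{equation}

Otherwise, clearing denominators, $W$ has a basis of integer vectors with entries bounded by $e^{G/2}$. Let $c$ be one of these, and let $z\in V$ be an integer vector of length at most $\lambda_k$. Multiplying vectors coordinatewise, we have
\[
cz-\frac{z_1}{u_1}\,cu=\bigl(0,c_2\ell_2(z),\dots,c_K\ell_K(z)\bigr),
\]
which has length at most $e^{G/2}\lambda_k$. Now $cu\in V$, and every point of $V$ is within $K\lambda_k$ of an integer point of $V$. So $cz$ differs from an integer point of $V$ by an integer vector of length at most $(e^{G/2}+K)\lambda_k<\lambda_{k+1}$. Thus $cz\in V$. It follows that $W$ is closed under multiplication. It then contains all powers of a vector with distinct coordinates, so $W=\Q^K$ by Vandermonde's determinant. This contradicts $k<K$ and proves \eqref{height}.

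We let $J$ be the complement of $I\cup\{j_0\}$, so that $\#J=K-k-1$.

\smallskip
\emph{Step 2: a basis adapted to $W$.} Apply Theorem \ref{davenport} with $\rho_i=1/\lambda_i$ for $i\le k$ and $\rho_i=e^G/\lambda_i$ for $i>k$. Take independent integer vectors attaining the new minima. Since $G>6K^2$, the first $k$ of them lie in $V$. Dividing their $i$-th coordinates by $u_i$, we get a basis $f_1,\dots,f_K$ of $\Q^K$ whose first $k$ vectors span $W$.

Besides the standard coordinates $r_i$ we use the coordinates $y_1=r_1$ and $y_i=r_i-r_1$ for $i\ge2$. For $p\in S$ we have
\begin{equation}\label{basis}
|r_i(f_j)|_p\le e^{w_{i,p}},\qquad
|y_i(f_j)|\le\exp\bigl(w_{i,\infty}+G\,\mathbf 1_{j>k}+3K^2\bigr),
\end{equation}
where
\[
w_{i,p}=-\log|u_i|_p,\qquad w_{i,\infty}=-\log(u_i\rho_{\pi(i)})+\mathbf 1_{i=1}\log Q .
\]
Let $v$ range over $S\cup\{\infty\}$. Then $|w_{i,v}|\le KL$, and by \eqref{mink}
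\begin{equation}\label{weights}
\sum_{i,v}w_{i,v}=\log Q-\sum_i\log\rho_i\le-(K-k)G .
\end{equation}

\smallskip
\emph{Step 3: an auxiliary polynomial.} Let $m=C_0K^6$, where $C_0$ is a large integer depending only on $S$. It suffices to show that there are no $K$-exceptional $L_1,\dots,L_m$ with
\[
L_1\ge(3m^3)^{2m},\qquad L_{h+1}\ge2m^3L_h ,
\]
for then there are only $O(m\log m)$ exceptional powers of two. Suppose that such $L_h$ exist, and mark the objects constructed from $L_h$ with a subscript $h$. Put $D=L_m$, $d_h=D/L_h$ and $d=\sum_h d_h\le2D/L_1$.

Consider polynomials in $m$ blocks of $K$ variables $r_{h,i}$, homogeneous of degree $d_h$ in the $h$-th block. There are at most $K^d$ possible exponents $\alpha=(\alpha_{h,i})$. Let $B=\sqrt{2(\#S+2)}$. Call $\alpha$ \emph{balanced} for an array of numbers $c_{h,i}\in[-1,1]$ if
\[
\Bigl|\sum_{h,i}c_{h,i}\Bigl(\frac{\alpha_{h,i}}{d_h}-\frac1K\Bigr)\Bigr|\le B\sqrt m .
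\]
For a uniformly random $\alpha$, the blocks contribute independent terms of mean zero and variance at most one. By Chebyshev's inequality, the proportion of unbalanced exponents is at most $B^{-2}$. We ask for a polynomial $\Phi$ such that:
\begin{enumerate}
\item[(a)] in the coordinates $r$, all its exponents are balanced for the arrays $w_{h,i,p}/(KL_h)$, $p\in S$, and for the array $\mathbf 1_{i\in J_h}$;
\item[(b)] in the coordinates $y$, all its exponents are balanced for the array $w_{h,i,\infty}/(KL_h)$.
\end{enumerate}
These are linear equations on the coefficients of $\Phi$. There are at most half as many equations as unknowns, and their coefficients are integers bounded by $2^d$. Siegel's lemma provides a solution $\Phi\ne0$ with integer coefficients bounded by $(2K)^d$.

Substitute $\sum_jt_{h,j}f_{h,j}$ for the $h$-th block of variables, and let $\gamma\,t^\beta$ be a nonzero term of the resulting polynomial. Put $\beta'_h=\sum_{j>k_h}\beta_{h,j}$. By \eqref{basis}, (a) and (b),
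\begin{align*}
\log|\gamma|_p&\le\sum_h\frac{d_h}K\sum_iw_{h,i,p}+BKD\sqrt m\qquad(p\in S),\\
\log|\gamma|&\le\sum_h\frac{d_h}K\sum_iw_{h,i,\infty}+BKD\sqrt m+\sum_hG_h\beta_h'+O(K^2d).
\end{align*}
The denominator of $\gamma$ is an $S$-number, so the left sides have a nonnegative sum. Using \eqref{weights} and $G_hd_h=D/(2K)$, we obtain
\begin{equation}\label{index}
\sum_h\frac{\beta'_h}{d_h}\ge\iota:=\sum_h\frac{K-k_h}{K}-O(K^2\sqrt m).
\end{equation}
The forms $t_{h,j}$ with $j>k_h$ span the annihilator of $W_h$, as do the forms $n_{h,j}$. Hence the bound \eqref{index} holds for every monomial of $\Phi$ in the coordinates $r_{h,i}$ $(i\in I_h)$, $n_{h,j}$ $(j\notin I_h)$, if $\beta'_h$ now denotes the degree in the $n_{h,j}$.

\smallskip
\emph{Step 4: reduction to Roth's lemma.} In each block, give weight $1$ to the $r_i$ with $i\in I\setminus\{i_0\}$, weight $0$ to $r_{i_0}$ and $r_{j_0}$, and weight $-1$ to the $r_j$ with $j\in J$. For a polynomial $f$ let $f^*$ be the sum of its terms of least weight. Then
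\[
n_{j_0}^*=r_{j_0}-\theta r_{i_0},\qquad n_j^*=r_j\quad(j\in J).
\]
Together with the $r_i$, $i\in I$, these forms are again a coordinate system. So the starred versions of distinct monomials in the $r_{h,i}$ $(i\in I_h)$ and $n_{h,j}$ cannot cancel. Therefore every monomial of $\Phi^*$ in the starred coordinates satisfies \eqref{index}, with $\beta_h'$ the degree in the $n_{h,j}^*$.

On the other hand, in the coordinates $r$ the polynomial $\Phi^*$ consists of some of the terms of $\Phi$. Regard it as a polynomial in the variables of nonzero weight, and pick a monomial $\mathfrak m$ with nonzero coefficient. This coefficient is homogeneous in each of the $m$ pairs $(r_{i_0},r_{j_0})$. Setting every $r_{i_0}$ equal to $1$ turns it into a nonzero $F\in\Z[X_1,\dots,X_m]$, of degree at most $d_h$ in $X_h$, with $\|F\|_2\le(4K)^d$. By (a), the degrees $a_h$ of $\mathfrak m$ in the variables $r_{h,j}$, $j\in J_h$, satisfy
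\[
\sum_h\frac{a_h}{d_h}\le\sum_h\frac{K-k_h-1}K+B\sqrt m .
\]
So the index of $F$ at $(\theta_1,\dots,\theta_m)$ is at least
\[
\iota-\sum_h\frac{a_h}{d_h}\ge\frac mK-O(K^2\sqrt m)\ge1,
\]
provided $C_0$ is large. However, \eqref{height} and the lower bound on $L_1$ give
\[
d_h\log\mathcal H(\theta_h)\ge\frac D{4K^2}>(3m^3)^m\,\frac{2D}{L_1}\log(4eK)\ge(3m^3)^m(d+\log\|F\|_2).
\]
This contradicts Theorem \ref{roth}.
\end{proof}

The next lemma is the only place where we need as many as eight generators.

\begin{lemma}\label{dioph}
For every $\eta>0$ there is an integer $C=C(\eta)\ge2$ with the following property. For all integers $A\ge2$, $n\ge1$ and all $y\in\T$, at most $\eta n^8$ elements $g\in F_n$ satisfy
\begin{equation}\label{window}
e^{-n/C}\le\Delta_A(gy)\le A^{-C}.
\end{equation}
Consequently, every $\Sigma_0$-invariant measure $\mu$ satisfies
\begin{equation}\label{uniform}
\mu\{x:0<\Delta_A(x)\le A^{-C}\}\le\eta\qquad\text{for all }A\ge2 .
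\end{equation}
\end{lemma}

\begin{proof}
The second assertion follows from the first by integrating over $y$ and letting $n\to\infty$. For the first we may assume $C^2\log A\le n$, and we regard $y$ as a real number.

For each $g$ satisfying \eqref{window}, choose $1\le a\le A$ and $b\in\Z$ with $|agy-b|=\Delta_A(gy)$. We say that $g$ \emph{belongs} to the fraction $r=b/(ag)$. Write the reduced denominator of $r$ as $a(r)u(r)$, where $u(r)$ is an $S$-number and $a(r)$ has no prime factor in $S$. Then $a(r)\le A$. Define the \emph{size} of $r$ by
\[
\sigma(r)=-\log\bigl(a(r)u(r)|y-r|\bigr).
\]
We have $ag=a(r)u(r)h$ for some $h\in\N$, and $\Delta_A(gy)=he^{-\sigma(r)}$. Thus
\[
\sigma(r)\ge C\log A,\qquad \sigma(r)-n/C\le\log h\le\sigma(r).
\]
We record three facts.

\smallskip
(i) Since $g/u(r)=a(r)h/a$, we have $\ord_pg=\ord_pu(r)+O(\sigma(r))$ for $p\in S$. By multiplicative independence, $O(\sigma(r)^8)$ elements belong to $r$.

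(ii) For $g$ belonging to $r$, the number $\log g$ is confined to an interval of length $n/C+\log A\le2n/C$. So $O(n^8/C)$ elements belong to $r$.

(iii) Let $r_1,\dots,r_K$ be distinct fractions of size at least $2L$, where $L\ge K\log A$ is a power of two. Suppose that the $u(r_i)$ have a common divisor $u_0$ with $u(r_i)/u_0\le e^{KL/4}$ for all $i$. Then $L$ is $K$-exceptional. Indeed, put $M=u_0\,a(r_1)\cdots a(r_K)$ and take $x=My$, $u_i=u(r_i)/u_0$ and $b_i=u_iMr_i\in\Z$. Then $|u_ix-b_i|\le A^Ke^{-2L}\le e^{-L}$.

\smallskip
Let $K_0$ be a large power of two, and let $C$ be large in terms of $K_0$.

First consider the fractions of size at least $2n/K_0$. Let $L$ be the power of two in $(n/(2K_0),n/K_0]$. As $u(r)\le ag\le e^{O(n)}$, there is $K_1=O(K_0)$, independent of $n$, such that $u(r)\le e^{K_1L/4}$ always. Since $L\ge C^2\log A/(2K_0)$, we have $L\ge K_1\log A$, and $L$ is not $K_1$-exceptional by Lemma \ref{exceptional}. By (iii) there are fewer than $K_1$ such fractions. By (ii) they account for $O(K_0n^8/C)$ elements.

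Every other fraction has size in $[2L,4L)$ for a power of two $L$ with $\frac14C\log A<L<n/K_0$. Let $K=K(L)$ be the largest power of two such that
\begin{equation}\label{three}
K\le n/L,\qquad K\le L/\log A,\qquad L\text{ is not $K$-exceptional}.
\end{equation}
Since $C$ is large, $K_0$ has these properties, so $K\ge K_0$. Cover the box of exponents $[0,n)^8$ by $O((n/(KL))^8)$ cubes of side $cKL$, where $c>0$ is a small constant. Consider the fractions of size in $[2L,4L)$ to which elements of one cube belong. By (i), their numbers $u(r)$, divided by their greatest common divisor, are at most $e^{O(cKL+L)}\le e^{KL/4}$. By (iii) there are fewer than $K$ of them. Using (i) again, the fractions of size in $[2L,4L)$ account in all for
\[
O\bigl((n/(KL))^8\cdot K\cdot L^8\bigr)=O(n^8K^{-7})
\]
elements.

Finally, fix $K$. If $K(L)=K$, then $2K$ violates one of the conditions \eqref{three}. Each of the first two is violated in this way by at most one $L$, and the third by $O(K^6\log K)$ values of $L$. Summing over the powers of two $K\ge K_0$, we find that the proportion of $g\in F_n$ satisfying \eqref{window} is
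\[
O\Bigl(\frac{K_0}C+\frac{\log K_0}{K_0}\Bigr).
\]
This is at most $\eta$ if first $K_0$ and then $C$ are chosen large enough.
\end{proof}

We will need to know that a sum of independent terms spreads out, unless their fluctuations stay near rationals with small denominators. The proof uses the Fourier method of Esseen and Hal\'asz \cite{Ha}.

\begin{lemma}\label{spread}
Let $A,B\in\N$. Let $\xi_1,\dots,\xi_M$ be independent random points of $\T$, let $\xi_j'$ be an independent copy of $\xi_j$, and suppose that
\[
\tau=\sum_j\PP\bigl(\Delta_A(\xi_j-\xi_j')\ge1/B\bigr)>0 .
\]
Then $\sum_j\xi_j$ lies in any given arc of length $1/B$ with probability $O(\tau^{-1/2}+A^{-1})$.
\end{lemma}

\begin{proof}
Put $\phi_j(k)=\mathbb Ee^{2\pi ik\xi_j}$. Majorizing the arc by a Fej\'er kernel bounds the probability by $O\bigl(B^{-1}\sum_{|k|<B}\prod_j|\phi_j(k)|\bigr)$. Also
\[
|\phi_j(k)|\le\exp\bigl(-\tfrac12(1-|\phi_j(k)|^2)\bigr)\le\exp\bigl(-4\,\mathbb E\|k(\xi_j-\xi_j')\|^2\bigr).
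\]
Let $\rho$ be the sum of the laws of the $\xi_j-\xi_j'$, restricted to $\{\Delta_A\ge1/B\}$ and divided by $\tau$. Jensen's inequality gives
\[
\prod_j|\phi_j(k)|\le\int e^{-4\tau\|ky\|^2}\,d\rho(y).
\]
Fix $y$ with $\Delta_A(y)\ge1/B$. By Dirichlet's theorem there is a reduced fraction $b/a$ with $1\le a\le B$ and $|ay-b|<1/B$. Necessarily $a>A$. As $k$ runs over $a$ consecutive integers, $ky$ runs over a translate of $a^{-1}\Z/\Z$, up to errors of at most $1/a$. So the sum of $e^{-4\tau\|ky\|^2}$ over these $k$ is $O(1+a\tau^{-1/2})$. The range $|k|<B$ is covered by $O(B/a)$ such blocks, and the lemma follows.
\end{proof}

For $P\in\N$, a \emph{$P$-arc} is an arc $[i/P,(i+1)/P)$ with $i\in\Z$, and a \emph{$P$-square} is a product of two $P$-arcs. The semigroup $\Sigma_0$ acts diagonally on $\T^2$. We now show that concentration at one scale forces concentration at all much smaller scales.

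\begin{lemma}\label{propagation}
For every $\delta\in(0,1)$ there are $C_1$ and $P_0$ such that the following holds for all integers $P\ge P_0$ and $R\ge R_0(\delta,P)$. Let $\nu$ be a $\Sigma_0$-invariant measure on $\T^2$, and let $U$ be a union of $D\ge2$ $P$-squares with $\nu(U)\ge\delta$. Then some union of at most $R^{C_1\log D/\log P}$ $R$-squares has $\nu$-measure at least $\delta/4$.
\end{lemma}

We will observe a random point through random multipliers, recording its position only when it falls in $U$. As long as the point is not pinned down, each observation carries some information. Adding independent copies amplifies this information to order $\log P$, and this bounds the number of observations needed. For the growth of entropy under convolution on $\T$ in a different setting, see \cite{LMP}.

\begin{proof}
Let $\eta=\delta^2/32$, let $C=C(\eta)$ be as in Lemma \ref{dioph}, and assume $R\ge P$. Put
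\[
A=\lfloor P^{1/(C+2)}\rfloor,\qquad B=A^{C+1},\qquad n=\lceil C\log R\rceil,
\]
so that $A/P\le1/B$. Suppose that $K\in\N$ has the following property:
\begin{equation}\label{hyp}
\begin{gathered}
\text{every union of at most $9A^4(D+1)^K$ $R$-squares}\\
\text{has $\nu$-measure less than $\delta/4$.}
\end{gathered}
\end{equation}
We will show that $K\le C'\log R/\log P$, where $C'\ge1$ depends only on $\delta$. Then \eqref{hyp} fails for some $K\le2C'\log R/\log P$, which gives the lemma with $C_1=4C'+1$ once $R$ is large.

Let $X$ have law $\nu$. Let $\mathbf g=(g_1,\dots,g_K)$ be uniform in $F_n^K$ and independent of $X$. Put $\omega_i=\mathbf 1_U(g_iX)$ and $\omega=(\omega_1,\dots,\omega_K)$. If $\omega_i=1$, let $Z_i\in\T^2$ be the lower left corner of the $P$-square containing $g_iX$. If $\omega_i=0$, let $Z_i=0$. For fixed $\mathbf g$, let $\mathcal G_i$ be the partition of $\T^2$ according to the values of $\omega,Z_1,\dots,Z_{i-1}$. It has at most $(D+1)^K$ atoms.

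\smallskip
\emph{Step 1: each observation is unpredictable.} Fix $i$. Given $\mathbf g$ and $X$, choose $X'$ according to $\nu$ conditioned on the atom of $\mathcal G_i$ containing $X$. Let $Z_i'$ be the corresponding observation of $X'$, and put $Y=g_i(X-X')$. We bound the probabilities of two events.

The first event is that both coordinates of $Y$ have $\Delta_A<1/R$. Then $g_iX$ lies in a union $\mathcal N(X')$ of at most $9A^4$ $R$-squares, determined by $\mathbf g$ and $X'$. Fix $\mathbf g$. For each atom $\mathfrak a$ of $\mathcal G_i$ choose a point $X'_{\mathfrak a}$ maximizing $\nu\{X\in\mathfrak a:g_iX\in\mathcal N(X'_{\mathfrak a})\}$. By invariance of $\nu$ and \eqref{hyp}, the event has probability at most
\[
\nu\Bigl\{X:g_iX\in\bigcup_{\mathfrak a}\mathcal N(X'_{\mathfrak a})\Bigr\}=\nu\Bigl(\bigcup_{\mathfrak a}\mathcal N(X'_{\mathfrak a})\Bigr)<\frac\delta4 .
\]

The second event is that $\omega_i=1$ and
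\begin{equation}\label{middle}
\text{some coordinate of $g_i(X-X')$ has }1/R\le\Delta_A\le A^{-C}.
\end{equation}
Let $\mathcal F_i$ be the partition defined like $\mathcal G_i$, but with $\omega_i$ omitted. It does not depend on $g_i$. Fix the $g_j$ with $j\ne i$ and an atom $\mathfrak b$ of $\mathcal F_i$ of positive measure, and let $\nu_{\mathfrak b}$ be the conditioned measure. Put $t=\nu_{\mathfrak b}(\omega_i=1)$, and let $\beta$ be the $\nu_{\mathfrak b}\times\nu_{\mathfrak b}$-measure of the set of pairs satisfying \eqref{middle}. Given $\mathbf g$ and $X\in\mathfrak b$, the second event has probability at most $\min(t,\beta/t)\le\sqrt\beta$ (and probability zero if $t=0$). By Lemma \ref{dioph}, the average of $\beta$ over $g_i$ is at most $2\eta$. So the second event has probability at most $\sqrt{2\eta}=\delta/4$.

Now $\PP(\omega_i=1)=\nu(U)\ge\delta$. Hence, with probability at least $\delta/2$, we have $\omega_i=1$ and some coordinate of $Y$ has $\Delta_A>A^{-C}$. The same coordinate of $Z_i-Z_i'$ then has $\Delta_A\ge A^{-C}-A/P\ge1/B$. So one of the two coordinate projections, say $\pi_i:\T^2\to\T$, satisfies
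\begin{equation}\label{unpredictable}
\PP\bigl(\Delta_A(\pi_iZ_i-\pi_iZ_i')\ge1/B\bigr)\ge\delta/4 .
\end{equation}

\smallskip
\emph{Step 2: amplification.} Given $(\mathbf g,\omega)$, let $X^1,\dots,X^A$ be independent, each with the conditional law of $X$. Let $Z_i^j$ be the observations of $X^j$, and let $\Lambda_i$ be the $B$-square containing $\sum_{j=1}^AZ_i^j$. We estimate the conditional Shannon entropy
\[
\mathcal E=H(\Lambda_1,\dots,\Lambda_K\mid\mathbf g,\omega)
\]
in two ways.

Fix $i$, and condition on $\mathbf g$, $\omega$ and all $Z_l^j$ with $l<i$. This determines $\Lambda_1,\dots,\Lambda_{i-1}$. The $X^j$ remain independent, each having the law of $\nu$ conditioned on its own atom of $\mathcal G_i$. Apply Lemma \ref{spread} to $\xi_j=\pi_iZ_i^j$. The quantity $\tau$ depends on the conditioning. It lies in $[0,A]$ and has mean at least $\delta A/4$ by \eqref{unpredictable}. So $\tau\ge\delta A/8$ with probability at least $\delta/8$, and in that case each value of $\Lambda_i$ has conditional probability $O((\delta A)^{-1/2})$. If $P_0$ is large, the chain rule gives
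\[
\mathcal E\ge K\,\frac\delta{20}\log A .
\]

For the upper bound, let $\Xi=\sum_jX^j$ and $M=\max F_n$. If $\omega_i=0$, then $\sum_jZ_i^j=0$. If $\omega_i=1$, then $\sum_jZ_i^j$ differs from $g_i\Xi$ by at most $A/P\le1/B$ in each coordinate. Thus, once we know the $BM$-square containing $\Xi$, each $\Lambda_i$ has $O(1)$ possible values. Hence
\[
\mathcal E\le2\log(BM)+O(K)=O(C\log R+K).
\]
For large $P_0$ the term $O(K)$ is at most half of the lower bound, and $\log A\ge\log P/(2C+4)$. Comparing the two bounds gives $K\le C'\log R/\log P$, as required.
\end{proof}

The concentration at one scale comes from Johnson's theorem. The next lemma plays the role of \cite[Lemma 3.1]{EF}.

\begin{lemma}\label{onescale}
Let $\mu$ be a $\Sigma_0$-invariant measure on $\T$ with $|\widehat\mu(1)|>c>0$, and let $\kappa>0$. For arbitrarily large $P$ there is a union of at least two and at most $P^\kappa$ $P$-arcs whose interior has $\mu$-measure greater than $c$.
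\end{lemma}

\begin{proof}
By the ergodic decomposition for $\Sigma_0$, we can write $\mu=(1-t)\,\mathrm{Leb}+t\mu'$, where $\mu'$ is an average of ergodic measures other than Lebesgue measure. Then $t\ge|\widehat\mu(1)|>c$. Theorem \ref{johnson} and the integral formula for entropy give $h_{\mu'}(T_{s_1})=0$. So for $P=s_1^j$ the partition into $P$-arcs has $\mu'$-entropy $o(\log P)$ as $j\to\infty$. By Markov's inequality, the $P$-arcs of $\mu'$-measure at least $P^{-\kappa/2}$ have total $\mu'$-measure tending to $1$. There are at most $P^{\kappa/2}$ of them, and we take them together with their neighbours.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
We may assume $\varepsilon\le1$. Suppose that the set of $q$ violating the conclusion is not thin. For each such $q$ choose a non-atomic measure $\mu_q$, invariant under $\Sigma_0$ and $T_q$, with $|\widehat{\mu_q}(k)|\ge\varepsilon$ for some $k\ne0$. Replacing $\mu_q$ by its image under $x\mapsto kx$, we may assume $k=1$.

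For some $\alpha>0$ and infinitely many $N$ there is then a set $Q_N\subset[1,N]$ of at least $N^\alpha$ such $q$ for which the numbers $\widehat{\mu_q}(1)$ lie in one quadrant. Choose $q$ uniformly from $Q_N$, and then $x$ according to $\mu_q$. The law of $x$ is $\Sigma_0$-invariant, and its first Fourier coefficient has modulus at least $\varepsilon/\sqrt2$. Passing to a subsequence of the $N$, we may assume that these laws converge weakly to a measure $\mu$. It is $\Sigma_0$-invariant and $|\widehat\mu(1)|>\varepsilon/2$.

We choose the constants in the following order. Put $\delta=\varepsilon^2/8$ and $l=\lceil4/\varepsilon\rceil$. Let $C=C(\delta/8)$ be as in Lemma \ref{dioph}, and let $C_1,P_0$ be as in Lemma \ref{propagation}. Choose $\kappa>0$ with
\[
2\kappa\, C_1\,l\,(C+2)\le\alpha/2 .
\]
Lemma \ref{onescale}, applied to $\mu$, gives $P\ge P_0$ and a union $U$ of at least two and at most $P^\kappa$ $P$-arcs whose interior has $\mu$-measure greater than $\varepsilon/2$. None of these objects depends on $N$.

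For large $N$ we have $t:=\PP(x\in U)>\varepsilon/2$. The map $(q,x)\mapsto(q,qx)$ preserves the joint law of $(q,x)$, so the $l$ events $\{q^jx\in U\}$, $0\le j<l$, all have probability $t$. By the Cauchy--Schwarz inequality, two of them intersect with probability at least $t^2-t/l\ge\delta$. Hence for some $1\le j<l$ the law $\nu$ of $(x,q^jx)$ satisfies $\nu(U\times U)\ge\delta$. This law is $\Sigma_0$-invariant.

Put $A=N^l$ and $R=A^{C+2}$. By Lemma \ref{propagation}, for large $N$ there is a union $V$ of at most $R^{2\kappa C_1}\le N^{\alpha/2}$ $R$-squares with $\nu(V)\ge\delta/4$. Call a pair $(q,x)\in Q_N\times\T$ \emph{good} if
\[
(x,q^jx)\in V\qquad\text{and}\qquad\Delta_A(x)>A^{-C}.
\]
The $\mu_q$ are non-atomic, so by \eqref{uniform} our random pair is good with probability at least $\delta/8$.

Suppose that two good pairs $(q,x)$ and $(\tilde q,\tilde x)$ give points of the same $R$-square. Then
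\[
\|(q^j-\tilde q^{\,j})x\|\le\|q^jx-\tilde q^{\,j}\tilde x\|+\tilde q^{\,j}\|x-\tilde x\|\le\frac{1+A}R\le A^{-C}.
\]
Since $|q^j-\tilde q^{\,j}|\le A$ and $\Delta_A(x)>A^{-C}$, this forces $q=\tilde q$. So at most $N^{\alpha/2}$ values of $q$ occur in good pairs. As $q$ is uniform in $Q_N$, we get $\delta/8\le N^{-\alpha/2}$, which is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E_1,E_2,\dots$ list the exceptional sets of Theorem \ref{finite}, for all choices of $s_1,\dots,s_8$ and all rational $\varepsilon>0$, together with the sets of $S$-numbers for all finite sets $S$ of primes. All these sets are thin. Choose $N_1<N_2<\cdots$ such that $E_1\cup\dots\cup E_k$ has at most $N^{1/k}$ elements in $[1,N]$ whenever $N\ge N_k$. Then
\[
E=\bigcup_k\bigl(E_k\cap[N_k,\infty)\bigr)
\]
is thin, and it contains all but finitely many elements of each $E_k$.

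Let $\Sigma\setminus E$ be infinite. Then $\Sigma$ is not contained in any $E_k$. In particular infinitely many primes divide elements of $\Sigma$, so $\Sigma$ contains multiplicatively independent $s_1,\dots,s_8$. Moreover, for each rational $\varepsilon>0$ it contains a number $q$ for which the conclusion of Theorem \ref{finite} holds. So a non-atomic $\Sigma$-invariant measure has $\widehat\mu(k)=0$ for all $k\ne0$, and is Lebesgue measure.

If an ergodic $\Sigma$-invariant measure has atoms, those of maximal mass form a finite set. Each $T_q$, $q\in\Sigma$, maps this set into itself, because $\mu\{qx\}\ge\mu\{x\}$. By ergodicity the set has full measure.
\end{proof}

\section{Further Discussion}

We first spell out two senses in which almost every infinitely generated semigroup is rigid.

\begin{corollary}\label{generic}
\textnormal{(a)} Let $\alpha>0$ and $N_j\to\infty$. Let $q_j$ be uniformly distributed in a subset of $[1,N_j]\cap\N$ with at least $N_j^\alpha$ elements. Then the $q_j$ almost surely generate a rigid semigroup.

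\textnormal{(b)} For all real $\theta\ge1$ outside a set of Hausdorff dimension zero, every infinite subset of $\{\lfloor10^n\theta\rfloor:n\in\N\}$ generates a rigid semigroup.
\end{corollary}

\begin{proof}
(a) For each $M$ we have $\PP(q_j\in E\cup[1,M])\to0$. So, almost surely, the $q_j$ take infinitely many values outside $E$.

(b) For fixed $M$, the numbers $\theta\le M$ with $\lfloor10^n\theta\rfloor\in E$ are covered by $10^{o(n)}$ intervals of length $10^{-n}$. Those $\theta$ for which this happens infinitely often therefore form a set of dimension zero.
\end{proof}

The last section of \cite{EF} discusses the relation between rigidity and equidistribution. Theorem \ref{finite} gives approximate equidistribution of \emph{all} periodic orbits with large denominator.

\begin{corollary}\label{sums}
Let $s_1,\dots,s_8$ and $\varepsilon$ be as in Theorem \ref{finite}, and let $q$ lie outside its exceptional set. For every sufficiently large $M$ coprime to $s_1\cdots s_8q$, the subgroup $H$ of $(\Z/M\Z)^\times$ generated by $s_1,\dots,s_8,q$ satisfies
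\[
\Bigl|\sum_{h\in H}e^{2\pi ibh/M}\Bigr|<\varepsilon\,\#H\qquad\text{for all $b$ coprime to $M$.}
\]
\end{corollary}

\begin{proof}
Otherwise the uniform measures on a sequence of orbits $\{bh/M:h\in H\}$, with $M\to\infty$, converge to an invariant measure $\mu$ with $|\widehat\mu(1)|\ge\varepsilon$. For $M>A$ the function $\Delta_A$ does not vanish on the orbit. By \eqref{uniform}, the open set $\{\Delta_A<A^{-C(\eta)}\}$ then has measure at most $\eta$, and the same follows for $\mu$. Since $A$ and $\eta$ are arbitrary, $\mu$ has no rational atom. It has no irrational atom either, as the orbit of such an atom would have infinite mass. So $\mu$ is non-atomic, contrary to the choice of $q$.
\end{proof}

The sum-product estimates originating in \cite{BGK} give much larger savings, but they require $H$ to be large in terms of the modulus. Corollary \ref{sums} makes no assumption on $\#H$.

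Three questions remain. First, can the eight fixed generators be replaced by $2$ and $3$? This would follow from Lemma \ref{dioph} for two generators, since the rest of the proof uses only nonlacunarity. Second, our set $E$ is not explicit, and we do not know whether every semigroup involving infinitely many primes is rigid. Third, by construction every finitely generated semigroup has only finitely many elements outside $E$. To prove that one of them is rigid along these lines, one would have to find a single $q$ that works in Theorem \ref{finite} for all $\varepsilon>0$.

\end{document}
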